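# Two Passes Suffice for Random Walks on Undirected Graph Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a $t$-step random walk on an $n$-vertex undirected graph can be simulated in two passes over an arbitrarily ordered edge stream with $(n+t)\cdot n^{o(1)}$ bits of memory, for every polynomial $t$ and with inverse-polynomial error. The previous two-pass bound was $\tilde O(n\sqrt t)$, which one pass already achieves and cannot improve. For $\mathrm{polylog}\,n\le t\le n^2$, our space bound is optimal up to the factor $n^{o(1)}$ among all algorithms with a constant number of passes. The result answers a question of Chen, Kol, Paramonov, Saxena, Song and Yu. It also separates undirected from directed graphs, on which no constant number of passes gives almost linear space.

## 1 Introduction

Random walks are a basic tool for ranking, clustering and sampling in large graphs. They are awkward to simulate when the graph is a stream of edges, because the edge needed next may already have gone by. The main question is how much memory a few passes require.

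Das Sarma, Gollapudi and Panigrahy [6] simulated a $t$-step walk in near-linear space with $O(\sqrt t)$ passes. Jin [8] settled the one-pass problem: the space complexity is $\tilde\Theta(nt)$ for directed graphs and $\tilde\Theta(n\sqrt t)$ for undirected graphs. Chen et al. [3] gave a two-pass algorithm for directed graphs with space $\tilde O(n\sqrt t)$. They also proved that, for constant $p$ and $t=n^\beta$ with $0<\beta\le1$, directed graphs need $\tilde\Omega(nt^{1/p})$ space in $p$ passes. They asked whether a second pass gives any improvement over $n\sqrt t$ on undirected graphs. Better bounds are known for random-order streams [9] and for graphs of large minimum degree [7].

We show that on undirected graphs the second pass reduces the space almost to the number of vertices plus the length of the output.

### 1.1 Multi-pass streaming model

The input is an undirected graph $G$ with $n$ vertices and $m$ edges, presented as an insertion-only stream in arbitrary order. Parallel edges are allowed, and a bound on $m$ is known in advance. The algorithm reads the stream a given number of times and then writes its output. We count working memory and do not restrict running time.

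### 1.2 Random walks

Let $d(x)$ be the degree of $x$. A random walk repeatedly follows a uniformly random edge at its current vertex. As in [8], an algorithm simulates the walk *within error $\varepsilon$* if its output $(v_0,\dots,v_t)$ is within $\ell_1$-distance $\varepsilon$ of the true distribution. We assume that $v_0$ is not isolated. We also assume that $G$ has no self-loops, since these can be counted and put back afterwards.

### 1.3 Our results

Logarithms are to base 2, and $N=\max\{n,m,t,1/\varepsilon\}$.

**Theorem 1.** A $t$-step random walk on an undirected graph can be simulated within error $\varepsilon$ in two passes using
$$(n+t)\cdot 2^{O\left((\log N)^{2/3}(\log\log N)^{1/3}\right)}$$
bits of memory. The starting vertex need not be known during the first pass.

For example, a walk of length $n$ needs $\Omega(n^{3/2})$ bits in one pass [8], and $n^{1+o(1)}$ bits suffice in two. On directed graphs the same walk needs $n^{1+\Omega(1)}$ bits for every constant number of passes [3]. Standard arguments show that further passes cannot improve Theorem 1 by much.

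**Theorem 2.** For every constant $p$ there is a constant $C$ such that, for $\log^C n\le t\le n^2$, simulating a $t$-step random walk on a simple undirected graph in $p$ passes within error $1/3$ requires $\Omega(n+t/\log t)$ bits.

The proof of Theorem 1 uses the spanning tree sampler of Anari, Liu and Vuong [1] as a black box. It also draws on several earlier ideas:

- Jumping to the exit of a region comes from algorithms for random spanning trees [10, 12, 15]. Those algorithms compute exit probabilities by solving linear systems, and they discard the skipped part of the walk. We can do neither.
- Time reversal was used for streaming walks in [8].
- Poisson processes of excursions are familiar from random interlacements [17].

## 2 A space lower bound

*Proof of Theorem 2.* We first adapt the gadget of [8]. Take sets $V_0,V_1,V_2$ of size $k=\lfloor c\sqrt{t/\log t}\rfloor$, where $c$ is a small constant. Join $V_0$ completely to $V_1$, and let $k^2$ random bits specify the edges between $V_1$ and $V_2$. From any vertex of $V_1$, a given edge between $V_1$ and $V_2$ is traversed within four steps with probability at least $1/(4k^2)$. Hence a $t$-step walk from $V_0$ reveals all these edges with probability at least $0.99$. The final memory state therefore determines $k^2$ random bits with probability at least $0.8$, so it has $\Omega(k^2)=\Omega(t/\log t)$ bits.

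For the bound $\Omega(n)$ we use pointer chasing [14, 19]. Alice and Bob hold uniformly random maps $[n']\to[n']$, which are applied alternately to the element $1$, Alice's first. For constant $k$, a $k$-round protocol in which Bob speaks first needs $\Omega(n')$ bits to compute the parity of the $k$-th pointer with error at most $1/3$.

Take $k=2p+1$ and $n'=\lfloor n/(k+1)\rfloor$. Build layers $0,\dots,k$, and join each vertex to its image in the next layer. The component of the starting vertex is a tree whose only vertex in layer $k$ is the $k$-th pointer. With probability $1-o(1)$ all preimage sets have size at most $\log n$, so this tree has $O(\log^k n)$ vertices. Hitting times in a tree are at most quadratic in its size, so a walk of length $\log^{2k+1}n$ finds the pointer with probability $1-o(1)$. The players can run a $p$-pass algorithm by exchanging its memory $2p-1$ times. ∎

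## 3 Networks and the first pass

#### Intuition

One pass would suffice if we had upper bounds, of total size about $t$, on the number of visits to each vertex: we could sample that many edges at each vertex. So the first pass should commit to a rough route for the walk, and the second should fill it in. The route must have almost exactly the right distribution. Probabilities computed from a sparsifier are not accurate enough, because their errors add up along the walk.

Our first observation is that a small sample of edges is enough to flip a coin whose bias is a hitting probability, with negligible error. We use such coins to jump out of a region. We propose the last step of the jump and trace the walk *backwards*, recursively, through a thin boundary layer. Once the backward walk is well inside the region, a coin decides whether it reaches the starting point. This event is not too rare, so the missing piece can be found later by repeated trials.

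These trials must in turn be supplied. We pool all trials in one region and cut them into excursions from the vertices that they visit most reliably. The excursions form a Poisson process. The long ones are traced in advance, and the short ones are supplied recursively.

### 3.1 Networks

Put $\ell=\lceil\log N\rceil$ and
$$B=\left\lceil 2^{\ell^{1/3}(\log \ell)^{2/3}}\right\rceil,\qquad K=\left\lceil 2^{\ell^{2/3}(\log \ell)^{1/3}}\right\rceil,$$
$$\delta=\frac1{16\ell},\qquad \eta=\frac{\delta}{4B},\qquad \alpha=\frac{\eta}{10},\qquad \lambda=20\ell .$$
We may assume that $N$ is large, so that $B$ exceeds every fixed power of $\ell$ that occurs below. *With high probability* (w.h.p.) means with probability at least $1-N^{-10}$.

**Lemma 3.** Let $Y_1,Y_2,\dots$ be an adapted sequence with conditional means $\mu_i$. Suppose that, given the past, each $Y_i$ either lies in $[0,y]$ or is a compound Poisson sum of terms in $[0,y]$. Then w.h.p. $\sum_{i\le k}Y_i\le 2\sum_{i\le k}\mu_i+O(\ell)y$ for all $k$.

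*Proof.* Since $e^u\le1+2u$ on $[0,1]$, the process $\exp(\sum_{i\le k}(Y_i-2\mu_i)/y)$ is a supermartingale. Apply the maximal inequality. ∎

When the terms are at most $y$ only w.h.p., we apply the lemma after truncating them.

Each edge of $G$ gives two *real arcs*. We add $d(x)$ *lazy* loops at $x$, so that $D(x)=2d(x)$ arcs leave $x$. Write $\mathrm{vol}(U)=\sum_{x\in U}D(x)$. A *step* is an arc together with a label in $[0,1]$, and reversing a step keeps its label. The *step measure* gives each arc mass 1, spread uniformly over the labels. A random step from $x$ thus has density $1/D(x)$.

A *network* $\mathcal N=(U,s,q)$ consists of:

- a *domain* $U$ of non-isolated vertices;
- a number $s_e\in[0,1]$ for each edge $e$, which depends only on the ends of $e$ and is zero unless both lie in $U$;
- a *rate* $q\in[1/t,1]$.

A real step along $e$ is *live* if its label is below $s_e$. A lazy step is live if its label is below $1-q$. All other steps from $U$ are *exits*. An *$\mathcal N$-walk* takes random steps up to and including its first exit. Its expected length from $x$ is $\mathrm{len}(x)\le 2/q\le2t$. The *restriction* $\mathcal N|_{U'}$ has domain $U'$ and sets $s_e=0$ on edges not inside $U'$.

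We view $\mathcal N$ as an electrical network with a ground vertex. Edge $e$ has conductance $s_e$. Each real arc $e$ leaving $x\in U$ gives an edge of conductance $1-s_e$ from $x$ to the ground, and the lazy loops give one more, of conductance $q\,d(x)$. Let $L$ be the Laplacian with the ground deleted. Define
$$\mathcal E(z)=z^{T}Lz,\qquad g=L^{-1},\qquad \gamma(x)=g(x,x),\qquad h_y(x)=g(x,y)/\gamma(y).$$
Let $R(x,y)$ be the effective resistance in $\mathcal N$. Let $R^G_e$ be the effective resistance between the ends of $e$ in $G$.

We use the following standard facts [11]. The matrix $g$ is symmetric. The walk from $x$ visits $y$ with probability $h_y(x)$, and takes $g(x,y)D(y)$ steps from $y$ in expectation. Given a visit to $y$, the number of steps from $y$ is geometric with mean $\gamma(y)D(y)$. If $\kappa(y)$ is the mass of the exits at $y$, then
$$\sum_y g(x,y)\kappa(y)=1. \tag{1}$$
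Also $1/D(x)\le\gamma(x)\le1/(q\,d(x))$. Turning live steps into exits can only decrease $g$.

**Lemma 4.**

(a) For $c,x,y\in U$ we have $\mathcal E(h_c)=1/\gamma(c)$ and $(h_c(x)-h_c(y))^2\gamma(x)\le2R(x,y)$.

(b) Let $e=\{x,y\}$ be an edge with $x\in U$. If $y\in U$ then $R(x,y)\le2R_e^G$. Otherwise $\gamma(x)\le2R^G_e$.

*Proof.* (a) The first claim is immediate from $h_c=g(\cdot,c)/\gamma(c)$. The second is trivial unless $R=R(x,y)<\gamma(x)/2$. Both terms in $R=(\gamma(x)-g(x,y))+(\gamma(y)-g(x,y))$ are nonnegative, so $\gamma(y)\ge g(x,y)\geq\gamma(x)/2$. Since $h_c(x)\ge h_y(x)h_c(y)$,
$$h_c(y)-h_c(x)\le1-h_y(x)\le R/\gamma(y)\le2R/\gamma(x).$$
Likewise $h_c(x)-h_c(y)\le R/\gamma(x)$. Finally, the difference is at most 1 in absolute value.

(b) Extend $z$ by zero outside $U$. Every edge $\{u,v\}$ of $G$ contributes at least $\frac12(z(u)-z(v))^2$ to $\mathcal E(z)$. Hence $(z(x)-z(y))^2\le2R^G_e\,\mathcal E(z)$ for all $z$. Now maximize over $z$. ∎

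For $\Lambda\ge2$, call $\mathcal N$ *$\Lambda$-tame* if $(1-s_e)\gamma(x)\le\Lambda R_e^G$ for each real arc $e$ leaving a vertex $x\in U$. By Lemma 4(b), tameness survives restricting the domain and raising the rate. The *leverage* of an electrical edge is its conductance times the resistance between its ends. In a $\Lambda$-tame network, each electrical edge arising from $e$ has leverage at most $\Lambda R^G_e$. All our networks will be $B^3$-tame.

### 3.2 The first pass

We maintain the degrees and a spectral sparsifier of the edges seen so far, in $n\ell^{O(1)}$ space by merge-and-reduce [13]. When $e$ arrives, let $R'_e$ be the resistance between its ends in the current graph, including $e$. We compute $r_e\in[R'_e,2R'_e]$, so that $r_e\ge R^G_e$.

As in online row sampling [4], $\sum_e r_e=O(n\ell)$. Indeed, fewer than $n$ edges join two components. Every other edge multiplies the number of maximal spanning forests by $1/(1-R'_e)\ge e^{R'_e}$, and this number stays below $N^{n}$.

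A *pack* at $x$ contains an independent $\mathrm{Poisson}(r_e)$ number of copies of each real arc $e$ leaving $x$, tagged with $r_e$. The first pass stores $M$ independent packs at every vertex, where $M=K^{O(1)}$ is fixed in Section 6. W.h.p. this takes $nM\ell^{O(1)}$ bits. Each later operation takes unused packs, so its samples are independent of the past.

**Lemma 5** (Anari, Liu and Vuong [1], Theorem 2 and Algorithm 1). Consider a connected weighted graph with $m'$ edges, each of leverage at most $p$. Let $\mu$ be the distribution on spanning trees proportional to the product of the weights. Consider the chain that extends the current tree to a uniformly random set of $\tau$ edges, and then draws a tree from $\mu$ conditioned to lie in this set. For every constant $c$ there is a constant $c'$ with the following property. If $m'p\log^{c'}m'\le\tau\le m'$, and the initial tree $T$ has $\log(1/\mu(T))\le\mathrm{poly}(m')$, then after $\log^{O(1)}m'$ steps the chain is within total variation distance $(m')^{-c}$ of $\mu$.

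**Lemma 6.** In a $B^3$-tame network, each of the following can be done w.h.p. with $B^{O(1)}$ packs at each vertex of $U$.

(a) Draw a Poisson process of steps from $U$, with any known intensity that has mass at most $B^4R^G_e$ on each real arc $e$.

(b) Find a sparse electrical network with $(1-\alpha)L\preceq\tilde L\preceq(1+\alpha)L$. We write $\tilde\gamma,\tilde R,\tilde{\mathcal E}$ for its quantities.

(c) Given $x,w\in U$, flip a coin whose bias is within $N^{-20}$ of $h_w(x)$.

(d) Compute, for any $c\in U$, a vector $z_c$ such that
$$\|z_c-h_c\|_\infty\le\alpha,\qquad \mathcal E(z_c)\le 4/\gamma(c),\qquad (z_c(x)-z_c(y))^2\gamma(x)\le16R^G_e$$
for all edges $e=\{x,y\}$ inside $U$. The same packs serve all $c$.

*Proof.* (a) Take the union of $B^4$ packs at each vertex, thin it, and attach labels. Lazy steps need no packs, because the degrees are known.

(b) Keep the lazy ground edges. Sample every other electrical edge with intensity $O(\alpha^{-2}\ell)B^3r_e$ and reweight. This is leverage score sampling [16], since a Poisson count is a limit of sums of Bernoulli variables.

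(c) Identify $w$ with the ground, which does not increase any leverage. By Wilson's theorem [18], the path from $x$ to the root in a random spanning tree is a loop-erased walk. So it ends with a live edge into $w$ with probability $h_w(x)$.

To sample the tree, round the $r_e$ up to multiples of $N^{-2}$ during the first pass. Split each electrical edge arising from $e$ into $N^{3}B^3r_e$ equal parallel copies, and each lazy ground edge into $N^3$ copies. Every copy has leverage at most $p=N^{-3}$. A batch of $B^3\ell^{O(1)}$ packs per vertex, with random copy indices, gives a Poisson sample of uniform intensity $p\,\ell^{O(1)}$ on the copies. One batch estimates $m'p$ within a factor 2, which fixes $\tau$. Each later batch supplies one step of the chain in Lemma 5. We start from a tree of lazy ground edges.

(d) Draw $O(\alpha^{-2}\ell)$ trees as in (c), with $w=c$. They give an estimate $\hat h_c$ with $\|\hat h_c-h_c\|_\infty\le\alpha/4$. By a union bound, the same packs work for all $c$. Now search a grid of polynomially small mesh for a vector $z$ with
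$$\|z-\hat h_c\|_\infty\le\alpha/2,\qquad\tilde{\mathcal E}(z)\tilde\gamma(c)\le2,\qquad (z(x)-z(y))^2\tilde\gamma(x)\le4\tilde R(x,y)\quad\text{for all }x,y\in U.$$
By Lemma 4(a), a rounding of $h_c$ qualifies. By (b) and Lemma 4(b), every such vector has the stated properties. ∎

These computations use space nearly linear in the data they read. We generate labels and other random variables to $\ell^{O(1)}$ bits, which changes the outcome with negligible probability.

### 3.3 Two procedures

The algorithm consists of two mutually recursive procedures. Each makes its decisions between the passes and assembles its walks after the second pass. They meet the following *contracts*.

**Trace$(\mathcal N)$** receives an adaptive sequence of queries $x\in U$, and answers each at once with an exit. It is then *closed*. After the second pass it outputs one walk per query. The joint distribution is the same as if each query had drawn a fresh $\mathcal N$-walk from $x$ and revealed only its exit.

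**Supply$(\mathcal N,X,S,b)$** receives a list $X$ of starting vertices, a stopping set $S$ and a number $b>0$. After the second pass it outputs independent $\mathcal N$-walks from the entries of $X$, each cut off when a live step first arrives in $S$. The call is *admissible* if:

- either $S=\emptyset$ or all entries of $X$ lie in $S$;
- $\gamma\le b/2$ on $S$;
- for each $u\in U$, these walks take at most $B^2D(u)(b+\gamma(u))$ steps from $u$ in total, in expectation.

We analyze an *ideal execution*, in which packs and memory are unlimited and coins are exact. In it, an oracle repairs each *accident*: it corrects an inaccurate estimate, or provides a walk or step that is missing. We show that the contracts hold exactly in the ideal execution, and that each accident is avoided w.h.p.

## 4 Tracing walks

### 4.1 Regions and layers

When Trace$(\mathcal N)$ is created, it applies Lemma 6(b) and (d) and covers its domain by regions. The construction is ball growing in the style of [2].

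**Lemma 7.** We can choose *centers* $c$, thresholds $\theta_c\in[0.6,\,0.75-\delta]$ and *kernels* $Z_c$ with the following properties.

(a) The kernels partition $U$. Each $w\in Z_c$ has $z_c(w)\ge\theta_c+\delta$ and $\gamma(w)\le3\gamma(c)$.

(b) Each vertex lies in $O(\ell^4)$ of the *regions* $C_c=\{u:z_c(u)>\theta_c\}$.

*Proof.* Divide $U$ into $O(\ell)$ classes by the value of $\lfloor\log\tilde\gamma\rfloor$. We treat each class in phases. At the start of a phase, let $W$ be the set of vertices of the class that are in no kernel.

While $W\ne\emptyset$, choose $c\in W$ with the least $\tilde\gamma(c)$. Let $n_i$ count the $w\in W$ with $z_c(w)\ge3/4-2i\delta$. Since $n_0\ge1$, there is an $i\le\ell$ with $n_{i+1}\le2n_i$. Set
$$\theta_c=3/4-(2i+1)\delta,\qquad Z_c=\{w\in W:z_c(w)\ge\theta_c+\delta\},$$
and delete from $W$ all vertices with $z_c\ge\theta_c-\delta$. Each phase places at least half of the remaining vertices in kernels, so there are $O(\ell)$ phases. This gives (a).

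For (b), fix a class, a phase and one of the $O(\ell)$ threshold values $\theta$. Suppose $u$ lies in the regions of $k$ centers with these parameters. If $c$ was chosen before $c'$, then $h_c(c')\le\theta-\delta+\alpha$, and
$$h_{c'}(c)=h_c(c')\gamma(c)/\gamma(c')\le\theta-\delta+4\alpha.$$
The sum of the $k$ functions $h_c$ is harmonic away from the $k$ centers, so it attains its maximum at one of them. Hence $k(\theta-\alpha)\le1+k(\theta-\delta+4\alpha)$, which gives $k\le2/\delta$. ∎

We store $z_c$ only on $C_c$. Since $h_c\ge1/2$ there,
$$\gamma(u)\ge g(c,u)\ge\gamma(c)/2\qquad(u\in C_c). \tag{2}$$
Define the *weight* of the region by $\omega_c=\gamma(c)\,\mathrm{vol}(C_c)$. By (2), $\omega_c\le2\,\mathrm{len}(c)\le4t$.

For a center $c$ and an index $k\in\{0,\dots,B-1\}$, put $\theta=\theta_c+2k\eta$ and
$$f=\min\{1,(z_c-\theta)_+/\eta\},\qquad A=\{\theta<z_c<\theta+2\eta\},\qquad I=\{z_c\ge\theta+2\eta\}.$$
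We call $A$ the *layer* and $I$ the *inner set*. Note that $Z_c\subseteq I$, and that
$$h_c(v)\le\theta+\eta+\alpha\le\theta_c+\delta/2\qquad\text{whenever }f(v)<1. \tag{3}$$

For fixed $c$ the layers are disjoint. The functions $f$ vary over disjoint ranges of $z_c$, so their energies $\tilde{\mathcal E}(f)$ sum to at most $\eta^{-2}\tilde{\mathcal E}(z_c)$. We can therefore find $B/2$ or more *usable* indices, each satisfying
$$|A|\le4|U|/B,\qquad\mathcal E(f)=O(B\ell^2)/\gamma(c). \tag{4}$$

Fix a usable index. We create additional exits where $f$ changes. For $e=\{x,y\}$ inside $U$, put
$$s^*_e=\frac{s_e}{\cosh(\lambda(f(x)-f(y)))}.$$
Let $\mathcal N^*=(U,s^*,q)$, and let $\mathcal M=\mathcal M_{c,k}$ be its restriction to $A\cup I=\{f>0\}$. An exit of $\mathcal M$ is *regular* if it is also an exit of $\mathcal N^*$. Let $\nu$ be the step measure restricted to regular exits, let $\nu(y)$ be its mass at $y$, and let $|\nu|$ be its total mass. In this section, $g',\gamma',h'$ and $\mathrm{len}'$ refer to $\mathcal M$.

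**Lemma 8.** Let $\mathcal N$ be $\Lambda$-tame, and let $w\in Z_c$.

(a) We have $(1-s^*_e)\gamma(x)\le(\Lambda+8\lambda^2/\eta^2)R^G_e$ for each real arc $e$ leaving $x\in U$. In particular, $\mathcal M$ is $(\Lambda+8\lambda^2/\eta^2)$-tame.

(b) W.h.p. an $\mathcal M$-walk from $w$ ends with a regular exit.

(c) We have $1/6\le\gamma(c)|\nu|=O(B\ell^4)$.

(d) We have $h'_w(x)=\Omega(1/(B\ell^2))$ for every $x\in I$.

*Proof.* (a) For $e=\{x,y\}$ inside $U$,
$$s_e-s_e^*\le\tfrac12 s_e\lambda^2(f(x)-f(y))^2. \tag{5}$$
Now use $|f(x)-f(y)|\le|z_c(x)-z_c(y)|/\eta$ and Lemma 6(d).

(b) We use the exponential conjugation of Combes and Thomas [5]. Let $\Phi=\mathrm{diag}(e^{\lambda f})$ and $T=\Phi L^*\Phi^{-1}$, where $L^*$ is the Laplacian of $\mathcal N^*$. The matrices $L^*$ and $L$ have the same diagonal. By the choice of $s^*$, the symmetric part of $T$ is therefore exactly $L$. Since $L\succeq N^{-1}\mathrm{Id}$, we get $\|T^{-1}\|\le N$. For $f(y)=0$ this gives
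$$g^*(w,y)=e^{-\lambda}T^{-1}(w,y)\le Ne^{-\lambda}.$$
So an $\mathcal N^*$-walk from $w$ visits $\{f=0\}$ with probability at most $4N^2e^{-\lambda}$.

(c) By (b), $1/2\le\sum_y g'(w,y)\nu(y)\le3\gamma(c)|\nu|$. For the upper bound, the exits of $\mathcal N$ in $C_c$ have mass at most $2/\gamma(c)$, by (1) and (2). The new regular exits have mass at most $\lambda^2\mathcal E(f)$, by (5). Now apply (4).

(d) The networks $\mathcal N$ and $\mathcal M$ have the same restriction $\mathcal N_1$ to $\{f=1\}$. Let $p(v)$ be the probability that an $\mathcal N_1$-walk from $v$ visits $c$. Stop the $\mathcal N$-walk when it leaves $\{f=1\}$. Then (3) gives
$$h_c(v)\le p(v)+\theta+\eta+\alpha,\qquad \gamma(c)\le\gamma_1(c)+\tfrac34\gamma(c).$$
Hence $p(x)\ge\eta/2$, $p(w)\ge\delta/3$ and $\gamma_1(c)\ge\gamma(c)/4$. By symmetry, an $\mathcal N_1$-walk from $c$ visits $w$ with probability $p(w)\gamma_1(c)/\gamma_1(w)\geq\delta/36$. Thus $h'_w(x)\ge\eta\delta/72$. ∎

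### 4.2 Description of the procedure

A *jump* from $w\in Z_c$ is an $\mathcal M_{c,k}$-walk from $w$. It is an initial part of an $\mathcal N$-walk, cut at a stopping time. We answer a query by making jumps, each starting where the previous one ended, until a jump ends with an exit of $\mathcal N$.

Each usable pair $(c,k)$ has a list $X_{c,k}$. If its layer is nonempty, it also has a *layer child* Trace$(\mathcal M|_A)$. Figure 1 gives the procedure.

> **Jump$(w)$**
>
> 1. Find $c$ with $w\in Z_c$. Take the next usable index $k$ of $c$, in cyclic order.
> 2. Repeat the following *round* until one is accepted.
>    - Draw a step $\sigma$ from $\nu/|\nu|$. Let $y$ be its tail.
>    - If $y\in I$, set $x=y$. Otherwise query the layer child at $y$. If the answer is live in $\mathcal M$, let $x\in I$ be its head. If it is not live, reject the round.
>    - Accept with probability $h'_w(x)$, using Lemma 6(c).
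> 3. Add one copy of $w$ and $B\ell^4$ copies of $x$ to $X_{c,k}$. Return $\sigma$.
>
> **When closed.** Close all layer children. For each pair $(c,k)$ that made $n_{c,k}>0$ jumps, call Supply$(\mathcal M_{c,k},X_{c,k},\emptyset,\,n_{c,k}\tilde\gamma(c))$.
>
> **After the second pass.** Assemble each jump from four consecutive parts:
>
> 1. the supplied walk from $w$, up to its last visit to $w$;
> 2. the first supplied walk from $x$ that visits $w$, cut at its first visit to $w$ and reversed;
> 3. the layer child's walk from $y$ to $x$, if there is one, reversed;
> 4. the step $\sigma$.

*Figure 1: Making a jump and assembling it.*

To draw $\sigma$, we sample Poisson processes of intensity $\tilde\gamma(c)\nu$ until one is nonempty, and take a uniformly random point of it. Lemma 6(a) applies because of Lemma 8(a) and (2). By Lemma 8(c), $O(\ell)$ attempts suffice w.h.p.

The procedure produces only regular exits. In the ideal execution, the oracle substitutes a jump with an irregular exit with the correct probability. This accident is covered by Lemma 8(b). By Lemma 8(d), part 2 of the assembly exists w.h.p.

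**Lemma 9.** Suppose the children meet their contracts.

(a) Trace$(\mathcal N)$ meets its contract.

(b) W.h.p. a jump takes $O(B\ell^5)$ rounds.

(c) Given the past, the walks that a jump requests from the layer child have expected total length at most $6\omega_c$. Moreover, its accepted vertex $x$ satisfies $\mathbb E\,g'(x,u)\le6\gamma(c)$ for every $u$.

(d) W.h.p. each call to Supply is admissible.

*Proof.* (a) Split an $\mathcal M$-walk from $w$ at its last visit to $w$. The initial loop is independent of the remainder, and part 1 has the distribution of this loop. Write the remainder as a path $\rho=(w=u_0,\dots,u_j=y)$ followed by an exit $\sigma$. Its density with respect to the step measure is
$$\gamma'(w)D(w)\prod_{i=0}^j\frac1{D(u_i)}=\gamma'(w)\prod_{i=1}^j\frac1{D(u_i)}.$$
The last product is the density of the event that an $\mathcal M$-walk from $y$ first reaches $w$ along the reversal of $\rho$. So, conditioned on a regular exit, the remainder can be generated as follows: draw $\sigma$ from $\nu/|\nu|$, run an $\mathcal M$-walk from its tail, and repeat until this walk reaches $w$.

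A round does exactly this, except that it replaces the walk after its arrival at $x\in I$ by a coin. Given acceptance and $x$, the omitted piece is an independent $\mathcal M$-walk from $x$, conditioned to visit $w$ and cut there. Part 2 is the reversal of such a walk. Thus each jump is a fresh $\mathcal M$-walk, and by the strong Markov property the jumps of a query form an $\mathcal N$-walk.

(b) A round is accepted with probability
$$\frac{1}{|\nu|}\sum_y\nu(y)h'_w(y)=\frac{\sum_y g'(w,y)\nu(y)}{\gamma'(w)|\nu|}\ge\frac1{6\gamma(c)|\nu|}.$$
Now apply Lemma 8(c).

(c) By the last display, the expected number of rounds with tail $y$ is at most $6\gamma(c)\nu(y)$. By (1), $\sum_y\nu(y)g'(y,u)\le1$. Multiplying by $D(u)$ and summing over $u$ proves the first claim. For the second, a round with tail $y$ satisfies $\mathbb E[g'(x,u)\mathbf 1_{\text{it reaches }I}]\le g'(y,u)$, by the strong Markov property. Sum this over all rounds.

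(d) For each jump, $g'(w,u)\le3\gamma(c)$ and $g'(x,u)\le\gamma'(u)$. By (c) and Lemma 3, w.h.p.
$$\sum_{v\in X_{c,k}}g'(v,u)\le3n_{c,k}\gamma(c)+B\ell^4\big(12n_{c,k}\gamma(c)+O(\ell)\gamma'(u)\big).$$
This is at most $B^2(n_{c,k}\tilde\gamma(c)+\gamma'(u))$. ∎

Give each jump from $Z_c$ the weight $\omega_c$.

**Lemma 10.** Consider a query at $x$, conditioned on the past.

(a) Its walk visits $Z_c$ with probability at most $2h_c(x)$. W.h.p. it makes $O(\ell^2)$ jumps from $Z_c$.

(b) The total weight of its jumps is $O(\ell^5)\,\mathrm{len}(x)$ in expectation, and $O(\ell^6t)$ w.h.p.

*Proof.* (a) On $Z_c$ we have $h_c\ge\theta_c+0.9\delta\ge1/2$, which gives the first claim. A jump from $Z_c$ that does not end the query ends with a step that is live in $\mathcal N$ but not in $\mathcal M$. One end $v$ of this step has $f(v)<1$. By (3), an $\mathcal N$-walk from $v$ visits $Z_c$ with probability at most
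$$\frac{\theta_c+\delta/2}{\theta_c+0.9\delta}\le1-\delta/3.$$
So, given a visit to $Z_c$, the number of jumps from $Z_c$ is dominated by a geometric variable of mean $3/\delta$.

(b) By (2), $g(x,u)\ge h_c(x)g(c,u)\ge h_c(x)\gamma(c)/2$ for $u\in C_c$. The expected weight is therefore at most
$$\frac6\delta\sum_c h_c(x)\omega_c\le\frac{12}\delta\sum_c\sum_{u\in C_c}g(x,u)D(u)=O(\ell^5)\,\mathrm{len}(x),$$
by Lemma 7(b). The same bound holds from the start of any jump, and each jump has weight at most $4t$. By Markov's inequality, each further $O(\ell^5t)$ of weight accumulates with conditional probability at most $1/2$. ∎

## 5 Supplying walks

Consider a call Supply$(\mathcal N,X,S,b)$. If $q=1$, we use the second pass to draw $\lceil B^3(bD(u)+2)\rceil$ independent steps from each $u\in U$, by reservoir sampling. We run the walks on these samples, using each at most once. This is the only place where the second pass is read.

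Suppose now that $q<1$. Compute $\tilde\gamma$ by Lemma 6(b), and put
$$P=\{u:\tilde\gamma(u)\le b\},\qquad a=B^3b,\qquad q'=\min\{1,Kq\},\qquad\mathcal N'=(U,s,q').$$
Then $\gamma\le2b$ on $P$ and $\gamma\ge b/2$ outside $P$. In particular, $S\subseteq P$.

A *tick* is a lazy step that is live in $\mathcal N$ but not in $\mathcal N'$. An *excursion* is an $\mathcal N$-walk from a vertex of $P$, cut off when a live step first arrives in $P$. It is *long* if it contains a tick outside $P$.

We create a child Trace$(\mathcal N'|_{U\setminus P})$. To *follow* $y\notin P$ means to query this child at $y$ and, as long as the answer is a tick, to query it again at the vertex of that tick. This traces an $\mathcal N$-walk from $y$ until it exits or enters $P$. Each lazy exit of $\mathcal N'$ is an exit of $\mathcal N$ with probability $q/q'$. Hence following $y$ takes $O(\ell q'/q)$ queries w.h.p.

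> **Between the passes**
>
> 1. Follow each entry of $X$ outside $P$.
> 2. Draw a Poisson process of ticks outside $P$, with intensity $a$ times the step measure. For each tick, at $y$ say, query the child once at $y$. If the answer is an $\mathcal N$-live step into $P$, *keep* the tick and follow $y$.
> 3. Close the child. Form a list $X'$ with $\mathrm{Poisson}(aD(x))$ copies of each $x\in P$, and call Supply$(\mathcal N',X',P,a)$.
>
> **After the second pass**
>
> 4. For each kept tick, concatenate the reversal of its first walk, the tick, and the followed walk.
> 5. From the walks supplied for $X'$, discard those that end with a tick outside $P$.
> 6. For each $x\in P$, put the walks from steps 4 and 5 that start at $x$ on a stack, in random order.
> 7. Build each requested walk, beginning with its part from step 1 if it has one. Whenever it is at a vertex of $P$ and has not finished, append the next entry of that vertex's stack.

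*Figure 2: The procedure Supply for $q<1$.*

**Lemma 11.** If the children meet their contracts, then so does Supply. If the call is admissible, then w.h.p. no stack or store of samples runs out, and the recursive call is admissible.

*Proof.* Let $\mu$ be the sum over $x\in P$ of $D(x)$ times the law of an excursion from $x$. Write a long excursion as a path $\rho=(u_0,\dots,u_j=y)$, its first tick, and a remainder. Under $\mu$, the density of $\rho$ and the tick is
$$D(u_0)\prod_{i=0}^j\frac1{D(u_i)}=\prod_{i=1}^j\frac1{D(u_i)}.$$
This is the density of the reversal of $\rho$ as an $\mathcal N'|_{U\setminus P}$-walk from $y$. The remainder is an independent $\mathcal N$-walk from $y$, stopped in $P$. Hence step 4 produces a Poisson process of long excursions with intensity $a\mu$.

Step 5 produces an independent Poisson process of all the other excursions, again with intensity $a\mu$. By superposition, the stack at $x$ holds a $\mathrm{Poisson}(aD(x))$ number of independent excursions from $x$. The contract follows from the strong Markov property and $S\subseteq P$.

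Now assume admissibility. For $x\in P$ we have $bD(x)\ge1/2$. So w.h.p. both the size of the stack and the multiplicity of $x$ in $X'$ lie between $aD(x)/2$ and $2aD(x)$. The expected demand at $x$ is at most $3B^2bD(x)$, and w.h.p. each walk takes $O(\ell)\gamma(x)D(x)$ steps from $x$. By Lemma 3, the demand is w.h.p. at most
$$(6B^2+O(\ell^2))\,bD(x)<aD(x)/2.$$
The same argument handles $q=1$, where $\gamma(u)D(u)\le2$.

In the recursive call, the values of $\gamma$ on $P$ are at most $2b\le a/2$. Its walks take at most $2aD(u)$ steps from each $u\in P$. For $u\notin P$, reversal gives
$$\sum_{x\in P}D(x)\,\mathbb E_x[\text{steps from }u\text{ before returning to }P]=D(u)\,\mathbb P_u[\text{reach }P]\le D(u)$$
in $\mathcal N'$. So the expected number of steps from $u$ is again at most $2aD(u)$. ∎

## 6 The two-pass algorithm

The *root* is Trace$(\mathcal N)$, where the domain consists of all non-isolated vertices, $s\equiv1$ and $q=1/t$. Every exit of this network is lazy. We make $O(\ell)$ queries, the first at $v_0$ and each later one at the vertex where the previous one ended. We then close the root and read the second pass. Finally, we concatenate the root's walks, delete the lazy steps, and output the first $t$ steps.

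The instances of Trace and Supply form a tree. Call the link to a layer child a *layer link*. Down the tree, domains never grow and rates never decrease. By (4), a path from the root has at most $H=\ell/\log(B/4)$ layer links. Both children of a Supply instance have rate $\min\{1,Kq\}$, so a path has at most $J=2\lceil\ell/\log K\rceil+1$ other links. The parameters were chosen so that
$$\ell^{H}=K^{O(1)},\qquad B^{J}=K^{O(1)}. \tag{6}$$

By Lemma 8(a), tameness worsens by at most $O(B^2\ell^4)$ per link, so all networks are $B^3$-tame. By Lemmas 9 and 11 and induction, all contracts hold in the ideal execution. It remains to bound the resources.

**Lemma 12.** Each vertex lies in the domains of $K^{O(1)}$ instances.

*Proof.* The layers of a region are disjoint. By Lemma 7(b), an instance therefore has $O(\ell^4)$ layer children and $O(B\ell^4)$ other children whose domains contain a given vertex. Sum over the $2^{O(H+J)}$ sequences of link types and use (6). ∎

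**Lemma 13.** Apart from the failure of events that hold w.h.p., each vertex uses $K^{O(1)}$ packs.

*Proof.* The *load* of a Trace instance is the maximum, over its centers $c$, of the number of queries whose walks visit $Z_c$. The root has load $O(\ell)$.

Suppose an instance has load $Q$. By Lemma 10(a), it makes $O(\ell^2Q)$ jumps from each kernel. These are distributed cyclically over at least $B/2$ indices. By Lemma 9(b), each layer child receives at most
$$\big(O(\ell^2Q/B)+1\big)\cdot O(B\ell^5)=O(\ell^7Q+B\ell^5)$$
queries. This also bounds the child's load.

Next consider the Trace child of Supply$(\mathcal N,X,S,b)$, and one of its centers $c$. Here $g,\gamma$ and $h$ refer to $\mathcal N$. Since $c\notin P$, we have $\gamma(c)\ge b/2$. The queries form chains: one for each entry of $X$ outside $P$, and at most two for each tick. A chain from $y$ traces an initial part of an $\mathcal N$-walk, so it visits $Z_c$ with probability at most $2h_c(y)$.

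Entries outside $P$ occur only when $S=\emptyset$. By admissibility they contribute at most $2B^2(b+\gamma(c))/\gamma(c)\le6B^2$ chains that visit $Z_c$, in expectation. By (1), the ticks contribute at most
$$\frac{4a}{\gamma(c)}\sum_y q'd(y)g(y,c)\le\frac{4aK}{\gamma(c)}\le8KB^3.$$
Each chain has $O(K\ell)$ queries w.h.p. By Lemma 3, the load is therefore $K^{O(1)}$, with an exponent independent of $b$ and of the position in the tree.

The load is thus reset at every child of a Supply instance, and is multiplied by $\ell^{O(1)}$ along layer links. By (6), all loads are $K^{O(1)}$, and so each region hosts $K^{O(1)}$ rounds. Apart from its query to the child, a round uses $B^{O(1)}$ packs at each vertex of its region and none elsewhere. Creating an instance uses $B^{O(1)}$ packs per vertex of its domain. Lemmas 7(b) and 12 finish the proof. ∎

The *cost* of a Trace instance is the sum of $\mathrm{len}(x)$ over its queries. The cost of Supply$(\mathcal N,X,S,b)$ is $b\,\mathrm{vol}(U)$ plus the sum of $\mathrm{len}(x)$ over the entries of $X$ outside $S$.

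**Lemma 14.** Apart from the failure of events that hold w.h.p., the total cost of all instances is $K^{O(1)}t$.

*Proof.* Let $W(i,j)$ be the total cost of the instances reached by $i$ layer links and $j$ other links. No instance in this group is an ancestor of another, so their operations form a sequence in time. We apply Lemma 3 to the whole group at once.

By Lemma 10(b), the jumps of the group have total weight $O(\ell^5)W(i,j)+O(\ell^7t)$. By Lemma 9(b) and (c), a jump of weight $\omega_c$ adds to the cost of its layer child an amount with conditional mean at most $6\omega_c$, which is $O(B\ell^5t)$ w.h.p. To the cost of its Supply child it adds at most
$$\tilde\gamma(c)\,\mathrm{vol}(C_c)+\mathrm{len}'(w)+B\ell^4\,\mathrm{len}'(x).$$
This is always $O(B\ell^4t)$. By Lemma 9(c), its conditional mean is $O(B\ell^4)\,\omega_c$.

Now consider a Supply instance. Its Supply child costs $a\,\mathrm{vol}(U)$, at most $B^3$ times its own cost. The expected cost of its Trace child is the expected total length of that child's walks, which has three parts:

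- The walks from step 1 of Figure 2 contribute at most the sum of $\mathrm{len}(x)$ over the entries outside $P$.
- The first queries of the ticks contribute at most $\sum_y aq'd(y)\cdot2/q'=a\,\mathrm{vol}(U)$.
- The walks followed from kept ticks are parts of a Poisson process of excursions of intensity at most $a\mu$. By the reversal identity in the proof of Lemma 11, applied to $\mathcal N$, they contribute at most $a\,\mathrm{vol}(U)$.

W.h.p. each entry or tick causes $O(\ell q'/q)$ queries of cost at most $2/q'$ each, and so contributes $O(\ell t)$.

Altogether, Lemma 3 gives
$$W(i,j)\le\ell^{O(1)}W(i-1,j)+B^{O(1)}W(i,j-1)+B^{O(1)}t,\qquad W(0,0)=O(\ell t).$$
Since $i\le H$ and $j\le J$, the claim follows from (6). ∎

*Proof of Theorem 1.* Choose $M=K^{O(1)}$ as in Lemma 13. The first pass uses $nK^{O(1)}$ bits and does not depend on $v_0$.

Between the passes we store the regions, the vectors $z_c$ on them, and a record of each round and query. Each value $s_e$ is computed when needed from the vectors stored at the ancestors. Every round uses a pack and every query makes a round, so there are $nK^{O(1)}$ records. The lists $X'$ are stored as multiplicities.

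In the second pass, a Supply instance of rate 1 draws $O(B^3(b\,\mathrm{vol}(U)+|U|))$ steps. By Lemmas 12 and 14, the total is $(n+t)K^{O(1)}$. We assemble the walks from the leaves upwards. Each step of an assembled walk is a second-pass sample, a recorded exit or a recorded tick, and none is used twice. Assembly therefore fits in the same space.

The algorithm aborts if it exceeds these bounds or runs out of packs or samples. Until a first failure, there are at most $(n+t)K^{O(1)}\le N^2$ instances, rounds and walks, each involving at most $N^3$ events that hold w.h.p. So the real and ideal executions can be coupled to agree except with probability $O(N^{-5})$.

In the ideal execution, the root's walks form an initial part of a lazy random walk from $v_0$. Each of them contains at least $t$ real steps with probability $(1+1/t)^{-t}\ge1/e$, so w.h.p. there are enough real steps. The $\ell_1$-error is $O(N^{-5})\le\varepsilon$, and the memory is $(n+t)K^{O(1)}$ bits. ∎

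## 7 Conclusion

Several questions remain open.

- Can the factor $N^{o(1)}$ in Theorem 1 be made polylogarithmic? It comes from losing a polylogarithmic factor at each layer link, and a power of $B$ at each other link.
- Does the theorem hold in the turnstile model? The main task is to obtain independent packs from a linear sketch.
- Can the computation between the passes be done in almost linear time?
- Can two passes and almost linear space produce a perfect sample?
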